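\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[headings]{fullpage}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bx}{\mathbf x}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Lbar}{\overline L}
\newcommand{\Hur}{\mathsf{Hur}_g(\mathbf x)}
\newcommand{\hH}{\widehat H}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
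\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dv}{div}

\title{Tropical covers and the heights of Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The locus of pointed curves carrying a function with prescribed zeros and poles is defined over $\QQ$, and the function puts canonical metrics on its tautological line bundles. We compute the resulting arithmetic intersection numbers, in every genus and for all products of cotangent lines and piecewise linear classes. Each number is a sum over the tropical covers that compute the double Hurwitz number, with a new weight $\pm(a\log a+b\log b-(a+b)\log(a+b))$ at each vertex. We deduce the prime factorization of the resultant of the Lyashko--Looijenga map, and express its logarithm through matrix elements on the Fock space.
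\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a genus $g$ and a vector $\bx=(x_1,\ldots,x_n)$ of nonzero integers with sum zero, and assume that $r=2g-2+n$ is positive. The \textit{Hurwitz locus}
\[
\Hur\subset\mathcal M_{g,n}
\]
consists of the pointed curves that carry a rational function $f$ with divisor $\sum x_ip_i$. It has dimension $r-1$. The function has $r$ critical values $b_1,\ldots,b_r$ in $\CC^\star$, which determine it up to finitely many choices. One can ask three kinds of question about this locus.

\begin{enumerate}[(i)]
\item {\bf Enumerative.} The number of functions with given critical values is the double Hurwitz number $H_g(\bx)$.
\item {\bf Geometric.} The locus is the main component of the double ramification cycle, and can be intersected with tautological classes.
\item {\bf Arithmetic.} The closure of the locus over $\ZZ$ has dimension $r$, and it has a height with respect to any $r$ metrized line bundles.
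\end{enumerate}

Tropical covers answer the first question~\cite{CJM1}. For the second, there are formulas for the cycle~\cite{JPPZ}, for its logarithmic refinement~\cite{HMPPS}, and for its descendant integrals~\cite{BSSZ}, and a $K$-theoretic version has recently been studied~\cite{ACH}. Cavalieri, Markwig and Ranganathan connected the first two questions~\cite{CMR}. They obtained $H_g(\bx)$ by pairing the logarithmic cycle with a piecewise polynomial, and proposed that such pairings be computed in general by tropical correspondence theorems. We prove a correspondence theorem for the third question.

\subsection{Main results}
The leading term of $f$ at $p_i$ is a nonzero element $\theta_i$ of $\mathbb L_i^{\otimes x_i}$, where $\mathbb L_i$ is the cotangent line. The leading terms at the poles embed $\Hur$ in the projective bundle of lines
\[
\PP\Bigl(\bigoplus_{x_i<0}\mathbb L_i^{\otimes x_i}\Bigr)\to\Mbar_{g,n},
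\]
which is defined over $\ZZ$. Along $\Hur$, a nonzero point of $\cO(-1)$ is a choice of $f$. We give it the norm $\max_k|b_k|$. The \textit{height} $\hH_g(\bx)$ is the arithmetic self-intersection number of $\overline{\cO(1)}$ on the normalized closure of $\Hur$.

There is a closely related invariant that involves no metric. The elementary symmetric function $e_j(b_1,\ldots,b_r)$ is a rational section of $\cO(j)$, and these $r$ sections define the Lyashko--Looijenga map. In characteristic zero they are regular and have no common zero. This fails in positive characteristic, because of wild ramification. The intersection of their divisors is a zero-cycle class supported over finitely many primes, and we write $R_p$ for its degree over $p$. We call $\prod_pp^{R_p}$ the \textit{Hurwitz resultant}.

Recall that $H_g(\bx)=\sum_\Gamma m_\Gamma$ is a sum over monodromy graphs. Read from the poles to the zeros, a monodromy graph gives a sequence of partitions $\lambda_0,\ldots,\lambda_r$, each obtained from the last by cutting one part or joining two. Put
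\[
S(\lambda)=\sum_{w\in\lambda}w\log w.
\]

\begin{mainthm}\label{thm:A}
For every $g$ and $\bx$, the height and the Hurwitz resultant are given by
\[
r!\,\hH_g(\bx)=\sum_pR_p\log p=\sum_\Gamma m_\Gamma\sum_{j=1}^r\frac{S(\lambda_j)-S(\lambda_0)}{j}.
\]
\end{mainthm}

The logarithms of the primes are linearly independent over $\QQ$, so the formula determines each $R_p$. No tameness hypothesis is needed.

Theorem~\ref{thm:A} is a special case of a general formula. A piecewise linear function $\varphi$ on the space of tropical covers determines a $\QQ$-line bundle on an integral model of $\Hur$. The level sets of $|f|$ attach a tropical cover to each complex cover, and evaluating $\varphi$ on it gives a metric. We denote the result by $\Lbar_\varphi$. The cotangent lines $\mathbb L_i$ arise in this way. Their metric is the one in which $\|dz\|=1$, where $z$ maps the largest critical point free disc around $p_i$ bounded by a level set of $|f|$ onto the unit disc.

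On the cone of a monodromy graph $\Gamma$, the function $\varphi$ is a linear form $\sum a_k(\Gamma)t_k$ in the positions $t_1\geq\cdots\geq t_r$ of the vertices. Give the $k$th vertex the weight
\[
\varepsilon_k(\Gamma)=S(\lambda_k)-S(\lambda_{k-1}).
\]
For a decreasing vector $a$, let $P(a)$ be the part of the permutohedron of $a$ on which $y_1\geq\cdots\geq y_r$. The integral of a linear form over $P(a)$ is a polynomial in $a$, and we use this polynomial to define the integral for all $a$.

\begin{mainthm}\label{thm:B}
For every piecewise linear function $\varphi$, the arithmetic self-intersection number of $\Lbar_\varphi$ on the Hurwitz locus is
\[
\widehat{\deg}\bigl(\Lbar_\varphi^{\,r}\bigr)=r!\sum_\Gamma m_\Gamma\int_{P(a(\Gamma))}\bigl(\varepsilon_1(\Gamma)y_1+\cdots+\varepsilon_r(\Gamma)y_r\bigr)\,dy_1\cdots dy_{r-1}.
\]
\end{mainthm}

Polarizing in $\varphi$ gives all mixed intersection numbers, including every arithmetic descendant $\widehat{\deg}\bigl(\overline{\mathbb L}_1^{\,k_1}\cdots\overline{\mathbb L}_n^{\,k_n}\bigr)$.

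The heights inherit the structure of double Hurwitz numbers. Let $M$ be the cut-and-join operator on the Fock space, and let $S$ act on the basis vector $v_\lambda$ by the scalar $S(\lambda)$.

\begin{mainthm}\label{thm:C}
Let $\nu$ and $\mu$ be the orders of the poles and of the zeros. Then
\[
\sum_g\hH_g(\bx)\,u^{2g-2+n}=\frac1{\prod_i|x_i|}\int_0^1\bigl\langle v_\nu\bigm|[e^{suM},S]\,e^{(1-s)uM}\bigm|v_\mu\bigr\rangle^\circ\,\frac{ds}s,
\]
where $\circ$ denotes the connected part. Moreover, for fixed $g$ and $n$ there are piecewise polynomials $P_I$ and $Q$ such that
\[
\hH_g(\bx)=\sum_{I:\,x_I\neq0}P_I(\bx)\log|x_I|+\sum_{w\geq1}Q(\bx,w)\log w,\qquad x_I=\sum_{i\in I}x_i.
\]
\end{mainthm}

In Section~\ref{sec:closed} we give closed formulas for totally ramified covers in all genera and for polynomials.

\subsection{Further discussion and future directions}
The special fibers of a Hurwitz space at small primes are poorly understood, and our proof does not describe them. It uses one relation that holds over $\ZZ$. When a cover breaks into an upper and a lower part, the product of the upper critical values is an explicit rational number times a generator of a line bundle (Proposition~\ref{prop:key}). This relation lets us cut the Hurwitz space down to its zero-dimensional strata. It also shows that the vertical components met along the way contribute nothing.

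Several of the ingredients have a history. In characteristic zero, relations of this type underlie the descendant calculation of Buryak--Shadrin--Spitz--Zvonkine~\cite{BSSZ}. The integral generator is an instance of the Deligne pairing~\cite{Del}. The study of the Lyashko--Looijenga map on a cone over $\Mbar_{g,n}$ goes back to~\cite{ELSV}. Grushevsky and Krichever used the ordered critical values of a harmonic function to study the geometry of $\mathcal M_{g,n}$~\cite{GK}. The recursion for the volume of $P(a)$ is in the spirit of Postnikov's work on permutohedra~\cite{Pos}.

Exact heights are known mostly for varieties with many symmetries, such as modular curves~\cite{Kuhn} and toric varieties~\cite{BPS,Mai}. The closest precedent for Theorem~\ref{thm:B} is the formula of Burgos Gil--Philippon--Sombra~\cite{BPS}, which writes a toric height as an integral over a polytope, and in which entropies also appear. Hurwitz loci are not toric in general, and for suitable $\bx$ they dominate $\mathcal M_g$. We know of no earlier calculation of their heights.

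The results have two limitations. First, the metrics are those determined by $f$. Passing to Arakelov or hyperbolic metrics adds an archimedean integral that we do not evaluate, and we obtain no formula for Faltings heights. Second, we do not treat the pluricanonical cycles of~\cite{CMR}, where there is no function $f$ from which to build the metrics. It would be interesting to find an arithmetic refinement of the leaky numbers.

\section{Tropical covers and polytopes}

\subsection{Monodromy graphs}
We draw tropical covers vertically, with the poles at the top.

\begin{definition}
A \textit{monodromy graph} $\Gamma$ of type $(g,\bx)$ is a connected loopless trivalent graph with first Betti number $g$ and $n$ labeled ends, whose vertices are numbered $1,\ldots,r$ from top to bottom and whose edges have positive integer weights. The $i$th end has weight $|x_i|$. It points up if $x_i<0$ and down if $x_i>0$. At each vertex the total weight going up equals the total weight going down. We put
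\[
m_\Gamma=\frac1{|\Aut\Gamma|}\prod_{e\text{ bounded}}w(e).
\]
\end{definition}

Let $\lambda_j$ be the partition formed by the weights of the edges and ends that meet a horizontal line with exactly $j$ vertices above it. We write
\[
c_j(\Gamma)=S(\lambda_j)-S(\lambda_0)=\varepsilon_1(\Gamma)+\cdots+\varepsilon_j(\Gamma).
\]
Suppose the critical values of a complex cover $f$ have distinct absolute values. Collapsing the connected components of the level sets of $|f|$ gives a monodromy graph. For fixed critical values, the automorphism-weighted number of covers with graph $\Gamma$ is $m_\Gamma$, by~\cite[Section~4]{CJM1}.

\subsection{Cuts and piecewise linear functions}
For a vertex $v$ of a stable graph, put $\chi_v=2g(v)-2+\val(v)$.

\begin{definition}
Let $1\leq j<r$. A \textit{cut of height $j$} is a stable graph $\gamma$ of genus $g$ with $n$ ends, whose vertices are divided into upper and lower vertices, with $\sum_{v\text{ upper}}\chi_v=j$. Every edge joins an upper vertex to a lower vertex and has a positive weight. The ends are weighted and directed as above, and every vertex is balanced.
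\end{definition}

There are finitely many cuts. A monodromy graph has one cut $\gamma_j(\Gamma)$ of each height, obtained by contracting the bounded edges that miss the $j$th horizontal line. The partition $\lambda_j$ can be read from this cut: it consists of the weights of the edges, the zeros on upper vertices, and the poles on lower vertices. This rule defines a partition $\lambda(\gamma)$ for every cut, and we put $c(\gamma)=S(\lambda(\gamma))-S(\lambda_0)$. The number $c_r$ depends only on $\bx$.

The cuts index the rays of the cone complex of tropical covers up to translation, which motivates the next definition.

\begin{definition}
A \textit{piecewise linear function} $\varphi$ consists of a rational number $A_r$ and a rational number $A(\gamma)$ for each cut $\gamma$. Its restriction to a monodromy graph $\Gamma$ is the linear form
\[
A_rt_r+\sum_{j<r}A(\gamma_j(\Gamma))\,(t_j-t_{j+1})=\sum_{k=1}^ra_k(\Gamma)\,t_k.
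\]
\end{definition}

Thus $a_1+\cdots+a_j=A(\gamma_j(\Gamma))$ for $j<r$, and $a_1+\cdots+a_r=A_r$.

\begin{example}\label{ex:pl}
The position $t_k$ of the $k$th vertex is piecewise linear. It has $A_r=1$, and $A(\gamma)$ is $1$ if $\gamma$ has height at least $k$ and $0$ otherwise. The position $t_{v(i)}$ of the vertex carrying the $i$th end is also piecewise linear. It has $A_r=1$, and $A(\gamma)$ is $1$ if the end is on an upper vertex and $0$ otherwise.
\end{example}

\subsection{The polytopes}\label{sec:polytopes}
Let $a\in\RR^r$ have partial sums $A_j=a_1+\cdots+a_j$, and write $Y_j$ for the partial sums of a vector $y$. For decreasing $a$ we have
\[
P(a)=\{y\in\RR^r:\ y_1\geq\cdots\geq y_r,\ \ Y_j\leq A_j\text{ for }j<r,\ \ Y_r=A_r\}.
\]
A subset $J\subset\{1,\ldots,r-1\}$ breaks $\{1,\ldots,r\}$ into consecutive blocks. Let $y^J$ be the vector obtained by averaging $a$ over each block. It depends only on the $A_j$ with $j\in J\cup\{r\}$. Put $h_j^J=A_j-Y_j^J$, which vanishes for $j\in J$.

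For $\varepsilon\in\RR^r$, define polynomials $v_J(a)$ and $I_J(a,\varepsilon)$ by descending induction on $J$. We start from $v_{\{1,\ldots,r-1\}}=1$, and set
\begin{equation}\label{eq:rec}
v_J=\sum_{j\notin J}h^J_j\,v_{J\cup j}\quad(|J|<r-1),\qquad I_J=\langle\varepsilon,y^J\rangle\,v_J+\sum_{j\notin J}h_j^J\,I_{J\cup j}.
\end{equation}

\begin{lemma}\label{lem:polytope}
If $a$ is decreasing, then $v_\emptyset=(r-1)!\vol P(a)$ and $I_\emptyset=r!\int_{P(a)}\langle\varepsilon,y\rangle\,dy$.
\end{lemma}

\begin{proof}
By continuity we may assume that $a$ is strictly decreasing. Let $F_J$ be the face of $P(a)$ on which $Y_j=A_j$ for all $j\in J$. It has dimension $m=r-1-|J|$, and we give it the measure $\prod_{j\notin J}dY_j$.

For $j\in J$ the inequality $y_j\geq y_{j+1}$ is redundant on $F_J$, because $y_j\geq a_j>a_{j+1}\geq y_{j+1}$. For $j\notin J$ it is an equality at the point $y^J\in F_J$. Hence $F_J$ is the union of the pyramids with apex $y^J$ over the faces $F_{J\cup j}$, and these have heights $h_j^J$. Integrating over the pyramids gives
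\[
m\vol F_J=\sum_{j\notin J}h_j^J\vol F_{J\cup j},\qquad
(m+1)\int_{F_J}\langle\varepsilon,y\rangle=\langle\varepsilon,y^J\rangle\vol F_J+\sum_{j\notin J}h_j^J\int_{F_{J\cup j}}\langle\varepsilon,y\rangle.
\]
So $m!\vol F_J$ and $(m+1)!\int_{F_J}\langle\varepsilon,y\rangle$ satisfy~\eqref{eq:rec}.
\end{proof}

\section{Hurwitz spaces over the integers}

In this section we construct the metrized line bundles $\Lbar_\varphi$ and prove the relation that they satisfy.

\subsection{Models}
Consider the stack over $\QQ$ of admissible covers of type $(g,\bx)$ with labeled simple branch points~\cite{ACV,HM}. It is proper and quasi-finite over $\Mbar_{0,r+2}$, and it maps to $\Mbar_{g,n}$ by stabilizing $(C,p_1,\ldots,p_n)$. Both this stack and $\Mbar_{g,n,\ZZ}$ have finite covers by schemes~\cite[Th\'eor\`eme~16.6]{LMB}. Taking a fiber product and normalizing, we obtain a normal scheme $\cX$, flat and projective over $\ZZ$, with the following properties.

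\begin{enumerate}[(i)]
\item There are morphisms from $\cX$ to $\Mbar_{g,n,\ZZ}$ and to $\Mbar_{0,r+2,\ZZ}$.
\item On the generic fiber $X$, both are induced by a family of admissible covers. Each component of $X$ is finite and surjective over $\Mbar_{0,r+2}$.
\item The scheme $X$ has the same degree $N$ over every component of $\Hur$.
\end{enumerate}

The last property is arranged by repeating components. An intersection number on the Hurwitz locus means the corresponding number on $\cX$, divided by $N$. By the projection formula it does not depend on the choices.

Let $\mathcal C\to\cX$ be the stable curve. We normalize $f$ by $b_r=1$, so that it is a rational function on $\mathcal C$. Another normalization changes the divisors below by principal divisors.

\subsection{Vertex divisors}
Let $z$ be a geometric point of $\cX$, of any characteristic. Let $R$ be the strict henselization at $z$, and let $C_v$ denote the components of the fiber $\mathcal C_z$.

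\begin{lemma}\label{lem:vertex}
For each $v$ there is an element $s_v$ of the fraction field of $R$, unique up to a unit, such that $s_vf$ has divisor $\sum x_ip_i$ near the smooth points of $\mathcal C_z$ on $C_v$. Put $V_v=\dv(s_v)$ and $f_v=(s_vf)|_{C_v}$. If a node with smoothing parameter $q$ joins $C_v$ to $C_{v'}$, then $f_v$ and $f_{v'}$ have opposite orders $w$ and $-w$ at this node, and
\[
V_v-V_{v'}=w\cdot\dv(q).
\]
\end{lemma}

\begin{proof}
Near a smooth point of the fiber, the Cartier divisor $\dv(f)-\sum x_ip_i$ does not meet the generic curve. It is therefore pulled back from a Weil divisor on $R$, which is Cartier by faithfully flat descent. Since $C_v$ is irreducible, this divisor does not depend on the point. This gives $s_v$.

After base change to a discrete valuation ring that dominates $R$ and has the same fraction field, the assertions about the node are the slope formula~\cite{BPR}. Hence $s_v/(s_{v'}q^w)$ is a unit in each such ring. The normal ring $R$ is the intersection of these rings, so $s_v/(s_{v'}q^w)$ is a unit in $R$.
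\end{proof}

Form the multiset in which $V_v$ appears $\chi_v$ times. It has $r$ elements. It is compatible with generization, because $\chi_v$ is additive when nodes are smoothed. So for each $j$ there is a coherent fractional ideal on $\cX$, given locally by the sum of the sheaves $\cO(V)$, where $V$ runs over the sums of $j$ members of the multiset.

Replace $\cX$ by the normalized blowup of these ideals. The multiset is then locally totally ordered. Indeed, a locally principal ideal is locally generated by one of any given set of generators. The first ideal thus provides a largest member, the second a largest remaining member, and so on. We obtain global Cartier divisors
\[
V_1\geq V_2\geq\cdots\geq V_r.
\]

\begin{lemma}\label{lem:generic}
On $X$, the multiset of vertex divisors is $\{-\dv(b_k)\}_k$. In particular the blowup does not change $X$.
\end{lemma}

\begin{proof}
The target of an admissible cover contains a chain of components joining $\infty$ to $0$. Group each component $T$ of the chain with the trees that hang from it. There is a local rational function $s_T$ on $X$ whose product with the target coordinate is a unit at the generic points of this group. Then $V_v=\dv(s_T)$ for the source components over the group, and $-\dv(b_k)=\dv(s_T)$ for the branch points in it.

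In a nearby smooth cover the group becomes an annulus. The Euler characteristic of its preimage is $-\sum\chi_v$, summed over the stable components above the group. It is also minus the number of branch points in the annulus. This proves the first claim. Consecutive $s_T$ differ by the smoothing parameter of a node, so the multiset is already totally ordered on $X$.
\end{proof}

For $j<r$, put $D_j=V_j-V_{j+1}$. At a point of $D_j$, call $v$ \textit{upper} if $V_v\geq V_j$ and \textit{lower} otherwise. Contract every edge of the dual graph that does not join an upper to a lower vertex. By Lemma~\ref{lem:vertex} the result is a cut of height $j$. The same lemma shows that the remaining nodes persist along $D_j$ with the same weights, so the cut is locally constant. We get a decomposition into disjoint Cartier divisors
\[
D_j=\sum_{\gamma\text{ of height }j}D_\gamma.
\]

\subsection{Metrics}
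We describe a metrized $\QQ$-line bundle by a $\QQ$-Cartier divisor together with its Green function $-\log\|1\|$.

On $X(\CC)$, let $t_1\geq\cdots\geq t_r$ be the functions $\log|b_k|$ in decreasing order. By Lemma~\ref{lem:generic}, $t_k$ is a Green function for $V_k$. The difference $\tau_j=t_j-t_{j+1}$ is a continuous function to $[0,\infty]$. Where it is positive, a circle or a node of the target separates the $j$ largest branch points from the others. Its preimage determines a cut of height $j$. This cut is locally constant on $\{\tau_j>0\}$, and on $D_j(\CC)$ it is the cut defined above.

Let $\tau_\gamma$ be equal to $\tau_j$ where the cut is $\gamma$, and to zero elsewhere. Since $\tau_j$ vanishes on the frontier of $\{\tau_j>0\}$, this is a continuous Green function for $D_\gamma$.

\begin{definition}
For a piecewise linear function $\varphi$, the metrized $\QQ$-line bundle $\Lbar_\varphi$ is given by the pair
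\[
\Bigl(A_rV_r+\sum_\gamma A(\gamma)D_\gamma,\ \ A_rt_r+\sum_\gamma A(\gamma)\tau_\gamma\Bigr).
\]
\end{definition}

\begin{example}\label{ex:psi}
The rational section $\theta_i$ of $\mathbb L_i^{\otimes x_i}$ has divisor $-V_{v(i)}$, where $C_{v(i)}$ contains $p_i$. So $\varphi=-t_{v(i)}/x_i$ gives the cotangent line, with its integral structure from $\Mbar_{g,n,\ZZ}$. The norm of $\theta_i$ is $e^{t_{v(i)}}$, and this is the metric described in the introduction.

By balancing, the largest vertex divisor is attained at a vertex with a pole. So $V_1$ is the maximum of the $V_{v(i)}$ with $x_i<0$, and $\varphi=t_1$ gives the bundle $\overline{\cO(1)}$ of Theorem~\ref{thm:A}.
\end{example}

\begin{lemma}\label{lem:integrable}
The bundle $\Lbar_\varphi$ is a difference of bundles with continuous semipositive metrics.
\end{lemma}

\begin{proof}
The piecewise linear function $\Phi=\sum_{k<l}(t_k-t_l)$ has the Green function $\sum_{k<l}\bigl|\log|b_k/b_l|\bigr|$, so $\Lbar_\Phi$ is semipositive.

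Over $\mathcal M_{0,r+2}$, a cover is locally determined by its branch points. There the Green function of $\Lbar_\varphi$ is locally $G(\log|b_1|,\ldots,\log|b_r|)$, where $G$ is continuous and is linear on each chamber of the braid arrangement. The slopes of $G$ lie in a finite set. For one large constant $K$, adding $K\Phi$ therefore makes every such $G$ convex. The continuous metric on $\Lbar_{\varphi+K\Phi}$ is then semipositive away from a proper analytic subset, and hence everywhere.
\end{proof}

\subsection{The product of the upper critical values}
Write $\Lbar_{\leq j}$ for the bundle attached to $t_1+\cdots+t_j$.

\begin{proposition}\label{prop:key}
Let $\gamma$ be a cut of height $j$. The restriction of $\Lbar_{\leq j}$ to the reduced scheme $(D_\gamma)_{\mathrm{red}}$ has a nowhere vanishing section, whose norm is $e^{-c(\gamma)}$ at every complex point. Likewise, $\Lbar_{\leq r}$ has a nowhere vanishing section on $\cX$ of constant norm $e^{-c_r}$.
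\end{proposition}

\begin{proof}
We prove both statements together, declaring every vertex to be upper when $j=r$.

\smallskip\noindent
{\sc The section at a point.} Let $z$ be a geometric point of $D_\gamma$, and let $C^+$ be the union of the upper components of $\mathcal C_z$. Its \textit{external points} are its markings and the nodes where it meets the lower components. Choose a rational section $\eta$ of $\omega^{\log}$ on $\mathcal C_z$ that is a generator at every node and marking. Define
\[
\sigma(z)=\prod_{P}f_v(P)^{\ord_P\eta}\cdot\prod_{Q\text{ external}}(\Res_Q\eta)^{-\ord_Qf_v}\cdot\prod_{v\text{ upper}}s_v^{-\chi_v}.
\]
Here $P$ runs over the smooth unmarked points of $\mathcal C_z$ on $C^+$. In the first two products, $C_v$ is the upper component through the point, and residues are taken on that component. The last product is a local generator of $\cO(V_1+\cdots+V_j)$. So $\sigma(z)$ is a nonzero element of the fiber of this bundle.

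The degree of $\eta$ on $C_v$ is $\chi_v$, so $\sigma(z)$ does not change when $s_v$ is multiplied by a unit. Now replace $\eta$ by $h\eta$, where $h$ is a rational function that is invertible at the nodes and markings. Weil reciprocity on the normalization of $C_v$ gives
\[
\prod_{P\in C_v}f_v(P)^{\ord_Ph}=\prod_Qh(Q)^{\ord_Qf_v},
\]
where $Q$ runs over the markings and the branches of nodes. Multiply these identities over the upper vertices. The two branches of each node of $C^+$ cancel, by Lemma~\ref{lem:vertex}. The external points cancel the change in the residues. Thus $\sigma(z)$ is independent of all choices.

\smallskip\noindent
{\sc Regularity.} Work \'etale locally near $z$. Twist $\omega^{\log}$ by a sufficiently ample sum of sections through smooth unmarked points, and take a general section of the twist. This produces a family of forms $\eta$ whose divisor is a combination of sections through smooth unmarked points. Every factor in the formula is then regular and invertible on $(D_\gamma)_{\mathrm{red}}$. These local sections agree at all geometric points, so they glue on the reduced scheme.

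\smallskip\noindent
{\sc The norm.} By continuity it is enough to treat a general complex point of each component of $D_\gamma\cap X$, or of $X$ when $j=r$. Since $X$ is finite over $\Mbar_{0,r+2}$, the target then has two components, or one when $j=r$. Every $f_v$ is nonconstant and has nonzero order at every node. We may therefore take $\eta=df_v/f_v$ on each $C_v$. Its zeros are the critical points and its residues are the orders of $f_v$. Let $B$ be the product of the $j$ upper critical values. The formula becomes
\[
B=\prod_{Q\text{ external}}(\ord_Qf_v)^{\ord_Qf_v}\cdot\sigma(z)=\pm\frac{\prod_{w\in\lambda(\gamma)}w^w}{\prod_{w\in\lambda_0}w^w}\cdot\sigma(z).
\]
In the second equality, the poles on lower vertices occur in both partitions and cancel. As a section of $\Lbar_{\leq j}$, the product $B$ has norm $1$. Hence $\|\sigma(z)\|=e^{-c(\gamma)}$.
\end{proof}

\section{The arithmetic correspondence}

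We use arithmetic intersection numbers for differences of continuous semipositive metrics~\cite{Mai,Zh}, which is permitted by Lemma~\ref{lem:integrable}. They satisfy the following induction formula~\cite{CT}. Let $\cY$ be an integral scheme, flat and projective over $\ZZ$, whose generic fiber $Y$ has dimension $m$. If $\Lbar$ is represented on $\cY$ by a divisor $D$ with Green function $G$, then
\begin{equation}\label{eq:induction}
(\Lbar^{m+1}\mid\cY)=(\Lbar^m\mid D)+\int_{Y(\CC)}G\,c_1(\Lbar)^m.
\end{equation}
A component $W$ of $D$ lying over a prime $p$ contributes $(L^m\cdot W)\log p$. The measure $c_1(\Lbar)^m$ has no mass on proper algebraic subsets.

Fix a piecewise linear function $\varphi$, and write $\Lbar=\Lbar_\varphi$.

\subsection{Moving to deeper strata}\label{sec:moving}
Let $W\subset\cX$ be an integral closed subscheme, and let $J$ be the set of $j<r$ with $W\subset D_j$. For each $j\in J$, the scheme $W$ lies in $D_{\gamma_j}$ for a single cut $\gamma_j$ of height $j$. The numbers $A(\gamma_j)$ and $A_r$ determine a vector $y=y^J$ as in Section~\ref{sec:polytopes}. With the conventions $y_{r+1}=0$ and $c(\gamma_r)=c_r$, put
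\[
\kappa(W)=\sum_{j\in J\cup\{r\}}(y_j-y_{j+1})\,c(\gamma_j),\qquad h(\gamma)=A(\gamma)-Y_j\quad\text{for $\gamma$ of height $j$}.
\]
If $\Gamma$ is a monodromy graph with $\gamma_j(\Gamma)=\gamma_j$ for all $j\in J$, then
\begin{equation}\label{eq:match}
\kappa(W)=\langle\varepsilon(\Gamma),y^J\rangle\qquad\text{and}\qquad h(\gamma_j(\Gamma))=h_j^J(a(\Gamma))\ \text{ for all }j<r.
\end{equation}
The first equality is summation by parts.

\begin{lemma}\label{lem:moving}
The restriction of $L$ to $W$ is represented by the divisor $D^W=\sum h(\gamma)D_\gamma|_W$, where the sum is over cuts whose height is not in $J$. If $W$ is flat over $\ZZ$, the corresponding Green function is $\kappa(W)+G^W$, where $G^W=\sum h(\gamma)\tau_\gamma$ is summed over the same cuts.
\end{lemma}

\begin{proof}
The vector $y$ is constant on blocks, so in additive notation
\[
\Lbar=\sum_{j\in J\cup\{r\}}(y_j-y_{j+1})\,\Lbar_{\leq j}+\sum_\gamma h(\gamma)\,(D_\gamma,\tau_\gamma).
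\]
By Proposition~\ref{prop:key}, the first sum restricts to the trivial bundle on $W$, with constant Green function $\kappa(W)$. In the second sum, consider a cut $\gamma$ of height $j\in J$. If $\gamma=\gamma_j$ then $h(\gamma)=0$. Otherwise $D_\gamma$ is disjoint from $W$ and $\tau_\gamma$ vanishes on $W(\CC)$.
\end{proof}

\subsection{Two vanishing results}
The first result disposes of the vertical components.

\begin{lemma}\label{lem:vertical}
Suppose that $W$ lies over a prime $p$ and has dimension $m>r-1-|J|$. Then $L^m\cdot W=0$.
\end{lemma}

\begin{proof}
We use descending induction on $|J|$. By Lemma~\ref{lem:moving}, we have $L^m\cdot W=L^{m-1}\cdot D^W$. If $|J|=r-1$ then $D^W=0$. Otherwise, each component of $D^W$ has dimension $m-1$ and lies in at least $|J|+1$ of the divisors $D_j$. It satisfies the hypothesis of the lemma, so it contributes zero.
\end{proof}

The second result disposes of the archimedean integrals. A \textit{stratum of type $J$} is an irreducible component $Y$ of $X\cap\bigcap_{j\in J}D_j$. On $X$, the divisor $D_j$ is pulled back from $\Mbar_{0,r+2}$. There it is the sum of the boundary divisors that separate $\infty$ and $j$ branch points from $0$ and the remaining ones. Consequently $Y$ has dimension $r-1-|J|$, and it maps finitely onto a boundary stratum parameterizing chains with $|J|$ nodes. In particular $Y$ lies in no further $D_j$. We write $\cY$ for its closure in $\cX$.

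\begin{lemma}\label{lem:arch}
If $Y$ is a stratum of dimension $m$, then $\int_{Y(\CC)}G^{\cY}c_1(\Lbar)^m=0$.
\end{lemma}

\begin{proof}
We may restrict to the locus over the interior of the stratum of $\Mbar_{0,r+2}$. This interior has $m$ coordinates, namely ratios of branch points on a common component of the chain. As in Lemma~\ref{lem:integrable}, the function $G^{\cY}$ is locally a continuous piecewise linear function of the logarithms of their absolute values. It bends only where two branch points on one component have the same absolute value. By Lemma~\ref{lem:moving}, we have $c_1(\Lbar)=dd^cG^{\cY}$ on this locus.

Consider a point where $G^{\cY}\neq0$. Then $\tau_j>0$ for some $j\notin J$, so a circle divides the branch points on one component into two nonempty groups. Scaling one of the groups is a direction tangent to every wall through the point, and $G^{\cY}$ has constant slope in this direction. After a monomial change of coordinates, $G^{\cY}$ is therefore locally the sum of a pluriharmonic function and a function of $m-1$ coordinates. So $(dd^cG^{\cY})^m$ vanishes near the point.
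\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Let $Y$ be a stratum of type $J$ and dimension $m$. The intersection $Y\cdot\prod_{j\notin J}D_j$ is a zero-cycle. Each of its points is a cover of a chain with one branch point on each component, and so has a monodromy graph. Let $n_\Gamma(Y)$ be the degree of the part with graph $\Gamma$. We claim that
\begin{equation}\label{eq:claim}
L^m\cdot Y=\sum_\Gamma n_\Gamma(Y)\,v_J(a(\Gamma)),\qquad(\Lbar^{m+1}\mid\cY)=\sum_\Gamma n_\Gamma(Y)\,I_J(a(\Gamma),\varepsilon(\Gamma)).
\end{equation}

Apply~\eqref{eq:induction} to the representative given by Lemma~\ref{lem:moving}. The constant part of the Green function contributes $\kappa(\cY)\,(L^m\cdot Y)$. The remaining part contributes zero, by Lemma~\ref{lem:arch}. A vertical component of $D^{\cY}$ has dimension $m=r-1-|J|$ and lies in at least $|J|+1$ of the $D_j$, so it contributes zero by Lemma~\ref{lem:vertical}.

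The horizontal components are closures of strata. For $j\notin J$, write $D_j\cdot Y=\sum e_{Y'}Y'$, where the $Y'$ are strata of type $J\cup j$. Let $\gamma_j(Y')$ be the cut of height $j$ on $Y'$. We have shown that
\[
(\Lbar^{m+1}\mid\cY)=\kappa(\cY)\,(L^m\cdot Y)+\sum_{j\notin J}\sum_{Y'}e_{Y'}\,h(\gamma_j(Y'))\,(\Lbar^m\mid\cY').
\]
When $m>0$, Lemma~\ref{lem:moving} also gives
\[
L^m\cdot Y=\sum_{j\notin J}\sum_{Y'}e_{Y'}\,h(\gamma_j(Y'))\,(L^{m-1}\cdot Y').
\]
Intersections with Cartier divisors commute, so $\sum_{Y'}e_{Y'}n_\Gamma(Y')=n_\Gamma(Y)$ for each $j$. By~\eqref{eq:match}, the two displayed recursions are those of~\eqref{eq:rec}. The claim~\eqref{eq:claim} follows by induction on $m$.

We sum~\eqref{eq:claim} over the components of $X$, with $J=\emptyset$. The cycle $D_1\cdots D_{r-1}$ on $X$ is the pullback of $r!$ reduced points of $\Mbar_{0,r+2}$. The multiplicity of a preimage is the local degree of $X\to\Mbar_{0,r+2}$, which counts nearby smooth covers. These covers have critical values of distinct absolute values, and they have the same monodromy graph as their limit. The scheme $X$ has degree $N/r!$ over the stack of covers with labeled branch points. So over each of the $r!$ points, the preimages with graph $\Gamma$ have total multiplicity $m_\Gamma N/r!$. Therefore $n_\Gamma(X)=Nm_\Gamma$. Dividing by $N$ and applying Lemma~\ref{lem:polytope} proves the theorem. \qed

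\subsection{Proof of Theorem~\ref{thm:A}}
By Example~\ref{ex:psi} we take $\varphi=t_1$, so that $a(\Gamma)=(1,0,\ldots,0)$ for every $\Gamma$. The polytope $P(a)$ is the simplex whose $j$th vertex has its first $j$ entries equal to $1/j$ and the rest zero. Its volume is $1/((r-1)!\,r!)$, and $\langle\varepsilon,y\rangle$ equals $c_j/j$ at the $j$th vertex. The mean of a linear form over a simplex is its mean over the vertices, so Theorem~\ref{thm:B} gives
\[
\hH_g(\bx)=\frac1{r!}\sum_\Gamma m_\Gamma\sum_{j=1}^r\frac{c_j(\Gamma)}j.
\]

We now compare this with the resultant. The critical values define a morphism $[b_1:\cdots:b_r]$ from $\Mbar_{0,r+2,\ZZ}$, and hence from $\cX$, to $\PP^{r-1}_\ZZ$. Let $\Lbar'$ be the pullback of the hyperplane bundle with its canonical metric. It is represented by $V'=\max_k(-\dv b_k)$ with Green function $t_1$. By Lemma~\ref{lem:generic}, the difference $\Lbar-\Lbar'$ is a vertical divisor $F=V_1-V'$ with Green function zero. The canonical height of projective space vanishes~\cite{BPS,Mai}, so $\widehat{\deg}\bigl((\Lbar')^r\bigr)=0$.

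Let $E_j$ and $E_j'$ be the divisors of $e_j$ as a section of $L^{\otimes j}$ and of $(L')^{\otimes j}$. Then $E_j=E_j'+jF$. The elementary symmetric functions have no common zero on $\PP^{r-1}_\ZZ$, so the $E_j'$ have empty intersection. The intersection product of the $E_j$ is therefore supported on $F$, where it equals
\[
E_1\cdots E_r=\sum_{k=1}^rE_1\cdots E_{k-1}\cdot kF\cdot E'_{k+1}\cdots E'_r.
\]
Take the degree over each prime $p$, multiply by $\log p$, and add. This gives
\[
\sum_pR_p\log p=r!\sum_{k=1}^r\widehat{\deg}\bigl(\Lbar^{k-1}\,(\Lbar-\Lbar')\,(\Lbar')^{r-k}\bigr)=r!\,\hH_g(\bx),
\]
since the sum telescopes. \qed

\begin{example}
Let $g=0$ and $\bx=(1,1,1,-3)$. There are three monodromy graphs. Each has $m_\Gamma=2$ and partitions $(3)$, $(2,1)$, $(1,1,1)$. By Theorem~\ref{thm:A}, the logarithm of the resultant is
\[
6\bigl((2\log2-3\log3)-\tfrac32\log3\bigr)=12\log2-27\log3.
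\]
We can confirm this directly. Write $f=(z-z_1)(z-z_2)(z-z_3)$. The model is $\PP^1_\ZZ$, with the differences of the $z_i$ as coordinates, and
\[
e_1=-\frac2{27}\prod_i(3z_i-z_1-z_2-z_3),\qquad e_2=-\frac1{27}\prod_{i<j}(z_i-z_j)^2.
\]
The first product takes the value $\pm2$ at each of the three zeros of the second. So the resultant of these binary forms has absolute value $(2/27)^6\cdot(1/27)^3\cdot2^6=2^{12}/3^{27}$.
\end{example}

\section{Properties of the heights}

\subsection{Heights as matrix elements on a Fock space}
Let $\alpha_w$, for $w\neq0$, satisfy $[\alpha_w,\alpha_{w'}]=w\,\delta_{w,-w'}$. The Fock space has basis $v_\lambda=\prod_{w\in\lambda}\alpha_{-w}\,v_\emptyset$, and $\alpha_w$ is adjoint to $\alpha_{-w}$. The operators in Theorem~\ref{thm:C} are
\[
M=\frac12\sum_{a,b\geq1}\bigl(\alpha_{-a}\alpha_{-b}\alpha_{a+b}+\alpha_{-a-b}\alpha_a\alpha_b\bigr),\qquad S=\sum_{w\geq1}(\log w)\,\alpha_{-w}\alpha_w.
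\]
The expansion of $\langle v_\nu|M^r|v_\mu\rangle$ is a sum over possibly disconnected monodromy graphs, in which a connected graph has weight $m_\Gamma\prod|x_i|$, see~\cite[Section~5.2]{CMR}. The connected part retains only the connected graphs.

\begin{proof}[Proof of Theorem~\ref{thm:C}, first part]
Inserting $S$ after the $j$th factor of $M$ multiplies the weight of a graph by $S(\lambda_j)$. So the coefficient of $u^r$ on the right hand side is
\[
\sum_\Gamma m_\Gamma\sum_{j=1}^r\bigl(S(\lambda_j)-S(\lambda_0)\bigr)\int_0^1\frac{s^{j}(1-s)^{r-j}}{j!\,(r-j)!}\,\frac{ds}s.
\]
The integral equals $1/(j\cdot r!)$, and Theorem~\ref{thm:A} applies.
\end{proof}

\subsection{Piecewise polynomiality}

\begin{proof}[Proof of Theorem~\ref{thm:C}, second part]
Fix a graph with numbered vertices and directed ends, but without weights. There are finitely many such graphs. Its balanced weightings are the positive lattice points in a flow polytope that depends linearly on $\bx$. By Theorem~\ref{thm:A}, its contribution to the height is a linear combination, with constant coefficients, of the sums
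\[
\sum_{\text{weightings}}w(e)\log w(e)\prod_{e'\text{ bounded}}w(e'),
\]
where $e$ is an edge or an end.

The sum of a polynomial over the positive lattice points of such a flow polytope is piecewise polynomial in the boundary data~\cite{CJM2}. If $e$ is an end or a separating edge, then $w(e)=|x_I|$ for some $I$, and we get a piecewise polynomial times $\log|x_I|$. Otherwise we fix the value $w(e)=w$. The remaining weightings are those of the graph cut at $e$, with boundary data $(\bx,w,-w)$. So the coefficient of $\log w$ is piecewise polynomial in $(\bx,w)$.
\end{proof}

\subsection{Closed formulas}\label{sec:closed}
Write $\varsigma(z)=e^{z/2}-e^{-z/2}$.

\begin{proposition}
For covers totally ramified over $0$ and $\infty$,
\[
\sum_{g\geq1}\hH_g(d,-d)\,u^{2g}=\frac1{d^2}\sum_{w=1}^{d-1}\log\Bigl(\frac wd\Bigr)\,\frac{\varsigma((d-w)du)}{\varsigma(du)}\int_0^1\varsigma(swdu)\,\varsigma((1-s)wdu)\,\frac{ds}s.
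\]
\end{proposition}

\begin{proof}
All covers are connected. In degree $d$ we may replace $S$ by $S-d\log d=\sum_w\log(w/d)\,\alpha_{-w}\alpha_w$, which annihilates $v_{(d)}$. We use the operators $\mathcal E_a(z)$ of Okounkov--Pandharipande~\cite{OP}, for which
\[
e^{zM}\alpha_ae^{-zM}=\mathcal E_a(-az),\qquad[\mathcal E_a(z),\mathcal E_b(y)]=\varsigma(ay-bz)\,\mathcal E_{a+b}(y+z),\qquad\langle\mathcal E_0(z)\rangle=\frac1{\varsigma(z)}.
\]
The coefficient of $\log(w/d)$ in the matrix element of Theorem~\ref{thm:C} is the vacuum expectation of $\mathcal E_d(sdu)\,\alpha_{-w}\alpha_w\,\mathcal E_{-d}((1-s)du)$. Move $\alpha_{-w}$ to the left and $\alpha_w$ to the right, and then commute the two remaining operators. The result is $\varsigma(swdu)\,\varsigma((1-s)wdu)\,\varsigma((d-w)du)/\varsigma(du)$.
\end{proof}

For instance, $\hH_1(d,-d)=\frac12\sum_{w<d}w^2(d-w)\log(w/d)$.

\begin{proposition}
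Let $\mu_1,\ldots,\mu_m$ be positive with sum $d$, where $m\geq2$. Then
\[
\hH_0(\mu_1,\ldots,\mu_m,-d)=\sum_{\emptyset\neq I\subsetneq\{1,\ldots,m\}}\log\Bigl(\frac{\mu_I}d\Bigr)\int_0^{\mu_I}y^{|I|-1}(d-y)^{m-|I|-1}\,dy.
\]
\end{proposition}

\begin{proof}
Read from the bottom, a monodromy graph merges the $m$ zeros into one block. We use Pitman's description of this process by trees~\cite{Pit}. Give a tree on $\{1,\ldots,m\}$ the weight $\prod\mu_i^{\deg(i)-1}$. Adding its edges in some order produces a monodromy graph, and the total weight of the ordered trees that produce $\Gamma$ is $m_\Gamma$.

The integrand of Theorem~\ref{thm:C} is therefore computed as follows. Delete each edge of a weighted tree with probability $s$, and sum $\mu_I\log(\mu_I/d)$ over the components $I$ that remain. By the weighted Cayley formula, a proper subset $I$ is a component with total weight
\[
\bigl((1-s)\mu_I\bigr)^{|I|-1}\cdot s\,\bigl(d-(1-s)\mu_I\bigr)^{m-|I|-1}.
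\]
Now integrate against $ds/s$ and substitute $y=(1-s)\mu_I$.
\end{proof}

\subsection{Covers of small height}
A cover $f$ over a number field $K$, with stable reduction, has height
\[
h(f)=\frac1{[K:\QQ]}\Bigl(\sum_{\iota:K\to\CC}\log\max_k|\iota(b_k)|-\sum_{\mathfrak p}\min_{x_i<0}\ord_{\mathfrak p}(\theta_i)\cdot\log\mathrm N\mathfrak p\Bigr)
\]
with respect to $\overline{\cO(1)}$. Put $h_0=(r-1)!\,\hH_g(\bx)/H_g(\bx)$.

\begin{corollary}
For every $\delta>0$, the covers with $h(f)<h_0-\delta$ are not Zariski dense in $\Hur$.
\end{corollary}

\begin{proof}
The bundle $L=\cO(1)$ is big on each component of $X$, and it has degree $H_g(\bx)/r!$ on $\Hur$. It is relatively nef over $\ZZ$, because the cotangent lines are nef in every characteristic~\cite{Keel}. On some component, the ratio $\widehat{\deg}(\Lbar^r)/(r\deg L^{r-1})$ is at least $h_0$.

For an ample bundle with a semipositive metric, Zhang's inequality says that the essential minimum is at least this ratio~\cite[Theorem~1.10]{Zh}. Apply it to $\Lbar+\epsilon\overline A$, with $\overline A$ ample, and let $\epsilon$ tend to zero. The limit is justified because $L$ is big, so that the height for $\overline A$ is at most a linear function of $h$ outside a divisor.
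\end{proof}

When all zeros and poles are simple, every $c_j(\Gamma)$ is nonnegative and $c_1(\Gamma)=2\log2$. In this classical case $h_0$ is positive, so the covers of sufficiently small height lie in a proper closed subset of the Hurwitz space.

\end{document}
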